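\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem*{main}{Main Theorem}
\newtheorem{teo}{Theorem}
\renewcommand{\theteo}{\Alph{teo}}
\newtheorem{conj}{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lema}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\PH}{{\rm PH}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The stable ergodicity conjecture]{Stable ergodicity is $C^r$ dense among partially hyperbolic diffeomorphisms, for every $r\ge 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Pugh--Shub stable ergodicity conjecture in every regularity $r=2,3,\dots,\infty$: a $C^r$ open and dense set of volume preserving partially hyperbolic diffeomorphisms is ergodic, and even Kolmogorov. There is no hypothesis on the dimension of the center bundle, on bunching or on dynamical coherence.

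The main tool is a Harnack inequality across Pesin unstable manifolds. It needs only two derivatives, except at one resonance between Lyapunov exponents. We remove that resonance by $C^2$ small perturbations, and we treat it directly when there is a third derivative.
\end{abstract}

\maketitle

\section{Introduction}

There are two classical answers to the question of whether a typical conservative system is ergodic, and they point in opposite directions. Near a nondegenerate integrable system, KAM theory provides a positive volume of invariant tori that no small smooth perturbation can remove. For a uniformly hyperbolic system, the argument of Hopf, Anosov and Sinai proves ergodicity, and proves it for all nearby systems too. Grayson, Pugh and Shub \cite{GPS} discovered that the second behavior can persist in the presence of a neutral direction. This led Pugh and Shub to predict that partial hyperbolicity is enough for it to prevail.

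Let $M$ be a closed connected manifold with a smooth probability measure $m$. Let $\PH^r_m(M)$ be the space of $C^r$ partially hyperbolic diffeomorphisms preserving $m$, with the $C^r$ topology. As in \cite{HHU}, a diffeomorphism is \emph{stably ergodic} if it is an interior point of the set of ergodic ones.

\begin{conj}[\cite{PS00}]\label{c1}
For every $r\ge2$, stable ergodicity is dense in $\PH^r_m(M)$.
\end{conj}

F.~Rodriguez Hertz, M.~Rodriguez Hertz and Ures \cite{HHU} proved this when the center bundle has dimension one. For larger centers there are results for several classes, under bunching, pinching or coherence assumptions \cite{AV,HS,LP,LZ}, or under assumptions on center expansion \cite{BDP,Co}. Avila, Crovisier and Wilkinson \cite{ACW} obtained density in the $C^1$ topology in general. Here we prove the conjecture itself, including the case $r=2$.

\begin{main}
For every $r\in\{2,3,\dots,\infty\}$, there is an open and dense subset of $\PH^r_m(M)$ all of whose elements have the Kolmogorov property. In particular, Conjecture \ref{c1} holds.
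\end{main}

The \emph{accessibility class} of a point consists of the points that can be reached from it by finitely many arcs in stable and unstable leaves. A diffeomorphism is \emph{accessible} if it has only one class, and \emph{essentially accessible} if every measurable union of classes is null or conull. Pugh and Shub divided their conjecture in two.

\begin{conj}\label{c2}
Stable accessibility is $C^r$ dense among partially hyperbolic diffeomorphisms, conservative or not.
\end{conj}

\begin{conj}\label{c3}
Every essentially accessible element of $\PH^2_m(M)$ is ergodic.
\end{conj}

Conjecture \ref{c2} was proved in \cite{HHU,BHHTU} for one-dimensional center, and in \cite{DW} for the $C^1$ topology. We need it in general, so we prove it along the way.

\begin{teo}\label{A}
Let $r\in\{2,3,\dots,\infty\}$. Every $C^r$ partially hyperbolic diffeomorphism is a $C^r$ limit of smooth ones that have a $C^1$ neighborhood of accessible diffeomorphisms. If it preserves $m$, these can be taken to preserve $m$.
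\end{teo}

Burns and Wilkinson \cite{BW} proved Conjecture \ref{c3} under center bunching. We do not prove it in general, and for that reason the stability in the Main Theorem is in the $C^r$ topology, not the $C^1$ topology. Instead, we show that accessibility implies ergodicity as soon as the stable bundle twists in enough directions along the fastest unstable curves. The difficulty is to obtain and use this twisting for \emph{all} diffeomorphisms in a $C^2$ or $C^3$ neighborhood, where normal forms of high order are not available. With two derivatives our argument fails when all stable and unstable exponents have the same modulus. That case is excluded by the next result. Put $d_s=\dim E^s$, $d_u=\dim E^u$ and
$$\Theta(f)=\frac1{d_u}\int\log|\det Df|_{E^u}|\,dm+\frac1{d_s}\int\log|\det Df|_{E^s}|\,dm .$$

\begin{teo}\label{B}
The set $\{\Theta\ne0\}$ is open and dense in $\PH^2_m(M)$.
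\end{teo}

Several ideas are borrowed. Measuring non-integrability by \emph{templates}, which record one strong bundle along the leaves of the other, is due to Tsujii \cite{Ts} and Tsujii--Zhang \cite{TZ} for three-dimensional flows; see also Eskin--Potrie--Zhang \cite{EPZ}. Random perturbations were used for related purposes in \cite{Ts,LZ}. Lemma \ref{keep} is a version in measure of the Keepaway Lemma of \cite{HHU}, and its proof uses reparametrizations in the style of Yomdin \cite{Y}. Degree arguments for stable accessibility appear in \cite{DW}. The twists in Theorem \ref{B} come from Shub--Wilkinson \cite{SW}, Ruelle \cite{Ru} and Baraviera--Bonatti \cite{BB}; the last paper changes these integrals by $C^1$ small perturbations. The choice of times in \S\ref{robust} is a variant of Pliss' lemma.

\section{Preliminaries, notation and sketch of the proof}

Let $d=\dim M$. A diffeomorphism $g$ is \emph{partially hyperbolic} if it has an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles such that, for some Riemannian metric, some $\lambda=e^{-\gamma}<1$, and all unit vectors $v^s,v^c,v^u$ of these bundles at a common point,
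$$|Dg\,v^s|<\lambda\min(1,|Dg\,v^c|),\qquad \max(1,|Dg\,v^c|)<\lambda|Dg\,v^u| .$$
Our statements are local. We therefore fix a small $C^1$ open set $\N$ on which these inequalities hold with the same metric and the same $\lambda$, and on which $\|Dg^{\pm1}\|\le\Lambda$. We also fix thin closed invariant cone fields, so that vectors in the unstable cone are expanded by at least $\lambda^{-1}$. We regard $M$ as isometrically embedded in a Euclidean space. Every definition has a counterpart for $g^{-1}$, with $s$ and $u$ exchanged. The letters $C$ and $b$ denote large and small positive constants, which may change from line to line.

In a small $C^2$ chart in which the three bundles are close to complementary coordinate planes, let $S_a(z)$ be the point of the local stable leaf of $z$ whose $s$-coordinate exceeds that of $z$ by $a$. Define $U_a$ in the same way with unstable leaves. We call these maps \emph{slides}. We use the following known facts.

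\begin{enumerate}
\item[(F1)] The bundles depend continuously on $g\in\N$. If $g,g'\in\N$ coincide near $x,gx,\dots,g^nx$, then $E^s_g(x)$ and $E^s_{g'}(x)$ are $C\lambda^n$-close. There is $\theta\in(0,1/2]$, depending only on $\N$, such that the bundles are $\theta$-H\"older, uniformly on $C^2$ bounded subsets of $\N$. The strong leaves are uniformly as smooth as $g$ \cite{BP,HPS}.
\item[(F2)] Slides are local homeomorphisms that depend continuously on $a$ and on $g\in\N$. If $g$ is $C^2$, they are $\theta$-H\"older and absolutely continuous. Their Jacobian is $1+O(|a|^\theta)$, both as maps of the chart and as holonomies between parallel coordinate transversals \cite{BP,PSW}. The constants depend polynomially on the $C^2$ norms of the chart and of its inverse.
\item[(F3)] For $r\ge2$, smooth conservative diffeomorphisms are $C^r$ dense among $C^r$ conservative ones (\cite{Z}; see the introduction of \cite{Av}).
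\item[(F4)] If $g$ is conservative and $C^r$, $r\ge2$, then almost every $x$ has a $C^r$ Pesin unstable manifold $\W^+(x)\supset\W^u(x)$, tangent to the sum of the Oseledets spaces with positive exponent. A null set meets almost every $\W^+(x)$ in a set of zero leaf volume \cite{Pe,PS89}. Each set in the Pinsker algebra is, modulo null sets, a union of such manifolds, and also a union of Pesin stable manifolds \cite{LY}.
\end{enumerate}

\subsection{Proof of Theorem \ref{A}}

Fix $k_0\ge2$ with $\Lambda\lambda^{k_0/2}<1$. A curve $\Gamma:[0,1]\to M$ is \emph{flat of size $\rho$} if it is tangent to the unstable cone, $|\Gamma'(0)|=\rho$, and $|\Gamma^{(j)}|\le\rho/10$ for $2\le j\le k_0$. A curve defined on another interval is first reparametrized affinely. A flat curve is flat on every subinterval of length at most $1/2$.

A \emph{polynomial pair of degree $R$} consists of a curve $\Gamma:[0,1]\to M$ and $d_s$-forms $\alpha(t)$ at the points $\Gamma(t)$, both polynomial of degree at most $R$ in some exponential chart of fixed radius. It is an \emph{$(R,l)$-relation} for $g$ if:
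\begin{enumerate}
\item $\Gamma$ is tangent to the unstable cone, and $e^{-Rl}\le|\alpha(t)|\le1$;
\item $g^l\Gamma$ is flat of size at least $1/R$;
\item the forms $\alpha_l=g^l_*\alpha$ satisfy $\big|\alpha_l(t)|_{E^s}\big|\le e^{-l/R}|\alpha_l(t)|$ for all $t$.
\end{enumerate}
A smooth $f\in\N$ is \emph{rough} if, for every $R$, there are arbitrarily large $l$ for which neither $f$ nor $f^{-1}$ has an $(R,l)$-relation.

\begin{prop}\label{generic}
Rough diffeomorphisms are $C^\infty$ generic among the smooth elements of $\N$, and also among the conservative ones.
\end{prop}

\begin{prop}\label{access}
Every diffeomorphism that is $C^1$ close enough to a rough one is accessible.
\end{prop}

These are proved in \S\ref{rough} and \S\ref{acc}. Together with (F3) they give Theorem \ref{A}. Theorem \ref{B} is independent of them and is proved in \S\ref{res}.

\subsection{Proof of the Main Theorem}

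Let $g\in\N$ be conservative and $C^2$. At a regular point $x$, let $\chi=\chi_g(x)$ be the largest Lyapunov exponent, and let $-\chi'$ be the largest exponent in $E^s$. We call $x$ \emph{subcritical} if $\chi>\chi'$. We call it \emph{critical} if all exponents in $E^u$ equal $\chi$ and all exponents in $E^s$ equal $-\chi$. It is \emph{admissible} if it is subcritical, or if it is critical and $g$ is $C^3$. A regular point that is subcritical for neither $g$ nor $g^{-1}$ is critical.

In \S\ref{erg} we attach a template to almost every admissible point. It is a curve in the space $E^0$ of center directions with nonpositive exponent. The point is \emph{nondegenerate} if this curve spans $E^0$.

\begin{prop}\label{zeroone}
If $g\in\N$ is conservative, $C^2$ and accessible, and has a set of positive measure of nondegenerate points, then $g$ has the Kolmogorov property.
\end{prop}

A \emph{majorant} at $f$ is a Lipschitz function $h$ such that, for some $C$ and all $g$ that are $C^1$ close to $f$,
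$$\log\|Dg^j(z)\|\le C+\sum_{i<j}h(g^iz)\qquad(z\in M,\ j\ge0).$$
Its Birkhoff average $h^*$ under $g$ is at least $\chi_g$. For $f$ of class $C^2$, $n\ge1$ and $b>0$, the function $\frac1n\log\|Df^n\|+b$ is a majorant: cut an orbit into blocks of length $n$ in each of the $n$ possible ways, and average. So if $f$ is conservative, it has majorants whose integral is arbitrarily close to $\int\chi_f\,dm$.

\begin{prop}\label{nondeg}
Given $r\in\{2,3\}$ and $K,\kappa>0$, there is $\eps>0$ with the following property. Let $f$ be rough and let $h$ be a majorant at $f$. Let $g$ be conservative and $C^1$ close enough to $f$, with $\|g\|_{C^r}\le K$. Consider the points with $\chi-\chi'\ge\kappa$ if $r=2$, and the admissible points if $r=3$. Almost every such point with $h^*\le\chi+\eps$ is nondegenerate.
\end{prop}

We now deduce the Main Theorem. Let $\mathcal U\subset\N$ be a nonempty open subset of $\PH^r_m(M)$. We may assume that its elements and their inverses have $C^{\min(r,3)}$ norm at most $K$.

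Suppose $r=2$. By Theorem \ref{B}, after shrinking $\mathcal U$ and possibly passing to inverses, $\Theta\ge2\kappa>0$ on $\mathcal U$. Since $\int(\chi-\chi')\,dm\ge\Theta$, the set $\{\chi-\chi'\ge\kappa\}$ has measure at least $\kappa/\log\Lambda$ for every $g\in\mathcal U$. If instead $r\ge3$, almost every point is admissible for $g$ or for $g^{-1}$.

Take $\eps$ from Proposition \ref{nondeg} and let $\eps'>0$ be much smaller. Put $\mathcal X(g)=\int(\chi_g+\chi_{g^{-1}})\,dm$. Choose $f_0\in\mathcal U$ with $\mathcal X(f_0)\le\inf_{\mathcal U}\mathcal X+\eps'$, and majorants $h_\pm$ at $f_0^{\pm1}$ with $\int(h_++h_-)\,dm\le\mathcal X(f_0)+\eps'$. For $g\in\mathcal U$ near $f_0$, the two nonnegative functions $h_\pm^*-\chi_{g^{\pm1}}$ have total integral at most $2\eps'$. So both are at most $\eps$ outside a set of measure $2\eps'/\eps$.

By (F3) and Proposition \ref{generic} there is a rough $f\in\mathcal U$ near $f_0$. Every $g\in\mathcal U$ close enough to $f$ is accessible by Proposition \ref{access}. By Proposition \ref{nondeg}, one of $g$ and $g^{-1}$ has a set of positive measure of nondegenerate points. Hence $g$ is Kolmogorov by Proposition \ref{zeroone}. \qed

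\section{Roughness is generic}\label{rough}

\subsection{A Keepaway Lemma in measure}

In this subsection $g$ ranges over a $C^{k_0}$ bounded subset of $\N$.

\begin{lema}\label{flat}
There is $b_0>0$, depending only on $k_0$, with the following property. Let $K\ge1$, let $N$ be large in terms of $K$, and let $\rho$ be small in terms of $N$. If $\Gamma$ is flat of size $\rho$ and $0<\rho'\le K\rho$, then $[0,1]$ contains non-overlapping intervals, of total length at least $b_0$, on each of which $g^N\Gamma$ is flat of size $\rho'$.
\end{lema}

\begin{proof}
Cut $[0,1]$ into equal intervals of length $h\in[\lambda^{N/2}/2,\lambda^{N/2}]$, and let $\tilde\Gamma$ be $g^N\Gamma$ on one of them, reparametrized by $[0,1]$. Then
$$|\tilde\Gamma'|\ge\lambda^{-N/2}\rho/4,\qquad |\tilde\Gamma^{(k_0)}|\le h^{k_0}(\Lambda^N\rho+C_N\rho^2)\le\rho .$$
By interpolation, all derivatives of $\tilde\Gamma$ of orders $1$ to $k_0$ are at most $C(k_0)\max|\tilde\Gamma'|$. So $\tilde\Gamma$ is flat on an interval of length $b(k_0)$ containing a point of maximal speed. If $N$ is large, its size there is at least $10K\rho$. Half of that interval can be covered by pieces of size $\rho'$.
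\end{proof}

\begin{lema}\label{keep}
Given $K\ge3$ and $\eps>0$ there are $N,K'$ with the following property. Let $O$ be a closed ball with center $w$ and small radius $\rho$, and assume $d(g^{-j}w,w)\ge K'\rho$ for $1\le j\le N$. If $\Gamma\subset O$ is flat with size in $[\rho/K,\rho]$, then for large $l$ the set
$$\{t: g^j\Gamma(t)\notin O\text{ for }1\le j\le l\}$$
has measure at least $e^{-\eps l}$.
\end{lema}

\begin{proof}
Call a flat curve \emph{safe} if its size is in $[\rho/K,\rho]$ and its iterates $1,\dots,N-1$ miss $O$. If $K'$ is large, every flat curve of such a size within $4\Lambda^{2N}\rho$ of $w$ is safe. In particular $\Gamma$ is safe.

Given a safe curve, let $N'$ be the first time in $[N,2N)$ at which it meets $O$, or $N'=N$ if there is no such time. Apply Lemma \ref{flat} to $g^{N'}$ with $\rho'=100\rho$. Each resulting curve has two end pieces of relative length $1/200$, and one of them misses $O$. That piece is safe: it is close to $w$ in the first case, and no visit occurs before time $2N$ in the second. So we advance at least $N$ steps and keep a fraction $b_0/200$ of the parameters. It suffices to choose $N$ with $(b_0/200)^{1/N}>e^{-\eps}$.
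\end{proof}

\subsection{Proof of Proposition \ref{generic}}

Having an $(R,l)$-relation is a closed condition, by compactness. By Baire's theorem it is enough to fix a large $R$ and approximate a smooth $f$ by maps that, together with their inverses, have no $(R,l)$-relation for some large $l$.

Let $\{p_i\}$ be a maximal $l^{-3}$-separated set, and put $\epsilon=e^{-\sqrt l}$. Around each $p_i$ use a volume preserving chart from a fixed finite atlas, translated so that $p_i=0$. For a vector $w$ and a traceless matrix $W$, both of norm at most $1$, let $\psi_i$ be a conservative diffeomorphism supported in $B(p_i,Cl^{-3})$ with
$$\psi_i(z)=e^{\epsilon W}z+\epsilon w\qquad\text{on }B(p_i,3l^{-3}).$$
We obtain it by composing the time-$\epsilon$ maps of divergence free cutoffs of the fields $Wz$ and $w$. Choose the pairs $(w,W)$ uniformly and independently for each $i$. Let $\psi$ be the composition of the $\psi_i$ in a fixed order, and let $g=f\circ\psi$. The number of factors is polynomial in $l$. Hence $\psi$ and all its partial compositions tend to the identity in $C^\infty$, faster than any power of $1/l$.

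We claim that $g$ has an $(R,l)$-relation with probability tending to $0$, uniformly for $f$ in a $C^\infty$ bounded set. This suffices: if $\psi'$ is an independent copy of $\psi$, the claim applies both to $\psi'^{-1}f\psi$ and to its inverse.

Fix a large integer $J$, and suppose that $(\Gamma,\alpha)$ is a relation. On a short arc of $g^l\Gamma$ of fixed length, each $g^{-j}$ with $1\le j\le l$ contracts ambient distances by $\lambda^{1/2}$. So the points $y$ of that arc with $d(g^{-j}y,y)\le l^{-3/2}$ form a set of diameter $O(l^{-3/2})$. Choose $y$ outside these $l$ sets, and let $O$ be the ball of radius $l^{-2}$ around the nearest $p_i$. Write $\frac12O$ and $\frac23O$ for the concentric smaller balls. Choose parameter intervals $I_1,\dots,I_J$, with endpoints in $l^{-4}\Z$, whose images under $g^l\Gamma$ lie in $\frac12O$ and have sizes and mutual distances comparable to $l^{-2}$.

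Let $\bar g$ be obtained from $g$ by deleting the factors $\psi_i$ whose supporting balls meet $\frac23O$. Then $\bar g=g$ outside $O$. The first $l$ backward iterates of the $J$ arcs miss $O$, so over the intervals $I_a$ we have
$$(\bar\Gamma,\bar\alpha):=\bar g^l_*(\Gamma,\alpha)=g^l_*(\Gamma,\alpha).$$
Put $\bar E(t)=Dg^{-1}E^s_{\bar g}(g\bar\Gamma(t))$. If the next $l$ iterates of $\bar\Gamma(t)$ miss $O$, then $\bar E(t)$ is $C\lambda^l$-close to $E^s_g$, by (F1). Lemma \ref{keep} therefore gives
\begin{equation}\label{event}
{\rm Leb}\Big\{t\in I_a:\ \big|\bar\alpha(t)|_{\bar E(t)}\big|\le Ce^{-l/R}|\bar\alpha(t)|\Big\}\ge e^{-l/(4dR)}\qquad(a=1,\dots,J).
\end{equation}
The bundle $E^s_{\bar g}$ is H\"older. So \eqref{event} remains true, with another $C$, when the pair is replaced by a nearby element of a fixed net of $e^{C_1l}$ polynomial pairs. Here $C_1$ does not depend on $J$. There are only polynomially many choices of $O$ and of the intervals.

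Fix all these choices, and condition on the factors of $\bar g$. Then $(\bar\Gamma,\bar\alpha)$ is deterministic, and we need only consider the case where its $J$ arcs are positioned as above. The $J$ events \eqref{event} depend on disjoint sets of deleted factors, so they are independent.

To estimate one of them, fix $t$. Take $p_i$ within $l^{-3}$ of $\bar\Gamma(t)$, write $g=A\psi_iB$, and condition on $A$ and $B$. Let $z=\psi_i(B\bar\Gamma(t))$. Then $\bar E(t)=DB^{-1}e^{-\epsilon W}E(z)$, where the plane $E(z)$ depends only on $z$. The law of $(z,W)$ has density $O(\epsilon^{-d})$, and $z$ ranges over a set of volume $O(\epsilon^d)$. So we may fix $z$ and estimate the measure of the bad $W$.

Evaluating $B_*\bar\alpha(t)/|\bar\alpha(t)|$ on the image of an orthonormal basis of $E(z)$ under a matrix $L$ defines a homogeneous polynomial $Q(L)$ of degree $d_s$, with norm bounded below. In a fixed ball of matrices, $\{|Q|\le\tau\}$ has measure $O(\tau^{1/d})$ \cite{CW}. The map $(a,W)\mapsto ae^{-\epsilon W}$, $a\in[1,2]$, is injective and has Jacobian at least $b\epsilon^{d^2}$. Hence the inequality inside \eqref{event} has probability at most
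$$C\epsilon^{-d^2}e^{-l/(dR)}\le e^{-l/(2dR)}.$$
By Markov's inequality, each of the $J$ events has probability at most $e^{-l/(4dR)}$. The claim follows on taking $J>4dRC_1$. \qed

\section{Roughness implies stable accessibility}\label{acc}

Let $f$ be rough. In this section $f$ need not be conservative.

\subsection{Two preparatory lemmas}

\begin{lema}\label{forms}
There are $A,R$ and arbitrarily small $\eta>0$ with the following property. If $\alpha$ is a $d_s$-form on a ball $B(y,\eta^2)$, with $|\alpha(y)|\ge\eta$ and $\|\alpha\|_{C^{R+1}}\le\eta^{-2}$, then $\big|\alpha|_{E^s}\big|\ge\eta^A$ somewhere on $\W^u_{\eta^2}(y)$. The same holds with $s$ and $u$ exchanged.
\end{lema}

\begin{proof}
Repeated use of Lemma \ref{flat} with $K=2$ gives $C_1,\rho_1>0$ with this property: if $\eta=e^{-l/C_1}$ is small and $\Gamma$ is flat of size $\eta^4$, then $f^l\Gamma$ is flat of size $\rho_1$ on some subinterval. Choose $A$ so that $\eta^{A-2}\Lambda^{2dl}\le e^{-l}$. Next choose $R$ large, in particular $R\ge\max(1/\rho_1,(A+2)/\theta)$. Finally choose a large $l$ as in the definition of roughness.

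Suppose that $\alpha$ violates the conclusion. Take a geodesic of the unstable leaf of length $\eta^4$ starting at $y$. Along it $|\alpha|\ge\eta/2$. Replace the curve, and the form along it, by their Taylor polynomials of degree $R$. The errors are $O(\eta^{4R})$, so the new form is $O(\eta^A)$ on $E^s$. Normalizing it and restricting to the subinterval above gives an $(R,l)$-relation, which is a contradiction.
\end{proof}

A sequence of charts indexed by $j\ge0$ is \emph{tempered} if their radii are at least $e^{-o(j)}$, and each derivative of the charts and of their inverses is at most $e^{o(j)}$.

\begin{lema}\label{linear}
Let $k\ge1$, and consider an ergodic invariant measure with exponents $\lambda_1,\dots,\lambda_d$. For almost every $x$ there are tempered smooth charts $\zeta_j$ centered at $f^jx$, with axes tangent to Oseledets spaces, such that $\zeta_{j+1}f\zeta_j^{-1}$ has the same $k$-jet at $0$ as $L={\rm diag}(e^{\lambda_i})$.
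\end{lema}

\begin{proof}
Apply Oseledets' theorem to the cocycle $\zeta\mapsto\zeta\circ f^{-1}$ on $k$-jets of functions vanishing at the base point. The cotangent cocycle is a quotient of it, and Oseledets spaces map onto Oseledets spaces. So an Oseledets basis of $T_x^*M$ lifts to jets $\zeta^i$ with exponents $-\lambda_i$. Take as components of $\zeta_j$ the polynomials of degree $k$, in exponential coordinates, with jets $e^{\lambda_ij}\zeta^i\circ f^{-j}$. Their coefficients, and the inverse of their linear part, are at most $e^{o(j)}$.
\end{proof}

\subsection{Proof of Proposition \ref{access}}

We show that, for suitable $k$, each point $x$ given by Lemma \ref{linear} has a fixed neighborhood that lies in its $g$-accessibility class for all $g$ that are $C^1$ close to $f$. This is enough, for the following reason. A class with nonempty interior is open, because slides are local homeomorphisms. The union of the non-open classes of $f$ is thus compact and invariant. It carries no invariant measure, so it is empty, and $f$ is accessible. By compactness and (F2), for $g$ close to $f$ every class of $g$ meets the fixed neighborhood of $x$.

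Let $\beta>0$ be small in terms of $A,d,\theta,\gamma$, and let $k$ be large in terms of $\beta$. Take a small $\eta$ from Lemma \ref{forms}, and put $n=\lceil\beta^{-1}\log(1/\eta)\rceil$. We use the maximum norm. If $|z|,|L^nz|\le\eta$, then $|L^jz|\le\eta$ for $0\le j\le n$. On that set $\zeta_nf^n\zeta_0^{-1}-L^n$ is $O(e^{Cn}\eta^k)$ in $C^1$. By the choice of $k$, this error is negligible in what follows.

Let $\chi_u$ be the smallest exponent in $E^u$, and $-\chi_s$ the largest in $E^s$. Divide the $i$-th coordinate of $\zeta_0$ by
$$w_i=1,\qquad w_i=\max\big(e^{-\chi_un},e^{-(\chi_s+\lambda_i)n}\big),\qquad w_i=e^{-\lambda_in},$$
according to whether $i$ is a stable, center or unstable index. Call the new coordinates $(s,c,u)$. The corresponding weights at time $n$ are $w_i'=e^{\lambda_in}w_i$. We work in the box $|s|,|u|\le\eta$, $|c|\le e^{\gamma n/2}$. There the original center and unstable coordinates at time $0$ are at most $e^{-\gamma n/2}$. So are the center and stable coordinates at time $n$.

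The slope $dz_j/dz_i$ of $E^u$ is H\"older in the chart $\zeta_0$. The rescaling multiplies it by $w_i/w_j$, which is at most $1$ for a center index $j$ and at most $e^{-\gamma n}$ for a stable one. The same argument applies to $E^s$ in the chart $\zeta_n$. With $\delta=e^{-\theta\gamma n/3}$ we obtain
\begin{equation}\label{model}
\begin{aligned}
(ds,dc)&=(0,\mathsf A(s)\,du)+O(\delta|du|)&&\text{on }E^u,\\
(dc,du)&=(\mathsf B(u)\,ds,0)+O(\delta|ds|)&&\text{on }E^s.
\end{aligned}
\end{equation}
The matrices $\mathsf A,\mathsf B$ vanish at $0$ and are $\theta$-H\"older with constant $e^{o(n)}$. For $|s|,|u|\le\eta/2$ put $\Delta(s,u)=\mathsf A(s)u-\mathsf B(u)s$.

We claim that $\max|\xi\Delta|\ge\eta^{A+2}$ for every center covector $\xi$ with $\max|\xi_j|=1$. Take $j$ with $|\xi_j|=1$. Either $w_j=e^{-\chi_un}$ or $w_j'=e^{-\chi_sn}$. The two cases are symmetric under exchanging the times $0$ and $n$, so consider the first. Number the unstable indices $1,\dots,d_u$ so that $\lambda_1=\chi_u$, and let $e_1$ be the first basis vector. If the claim fails, taking $u=\eta e_1/2$ gives
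$$|\xi\mathsf A(s)e_1-\ell(s)|\le2\eta^{A+1},$$
where $\ell$ is linear of norm $O(1/\eta)$. By \eqref{model}, the form
$$\Big(\sum_i\xi_i\frac{w_1}{w_i}\,dz_i-\ell(s)\,dz_1\Big)\wedge dz_2\wedge\dots\wedge dz_{d_u}$$
is then at most $e^{o(n)}(\eta^{A+1}+\delta)$ on $E^u$ along $\W^s_{\eta^2}(x)$. Its norm at $x$ is at least $e^{-o(n)}$, and its $C^{R+1}$ norm is at most $e^{o(n)}/\eta$. For small $\beta$ this contradicts Lemma \ref{forms}.

We may therefore choose, one after another, vectors $\Delta_j=\Delta(s_j,u_j)$ forming a basis of the center whose inverse matrix has norm $O(\eta^{-(A+2)d})$. Put $N=\eta^{-(A+2)d-1}$. Let $h(s,u)=U_{-u}S_{-s}U_uS_s$, with slides taken in the rescaled coordinates. For real $\tau$, set
$$h_j^\tau=h(\{\tau\}s_j,\{\tau\}u_j)\circ h(s_j,u_j)^{\lfloor\tau\rfloor},$$
where $\{\tau\}$ is the fractional part. This is continuous in $\tau$.

By \eqref{model}, each quadrilateral $h(s,u)$ changes the stable and unstable coordinates by $O(\delta)$. As long as these are $O(N\delta)$, it changes $c$ by $\Delta(s,u)+O((N\delta)^\theta)$. If $\beta$ is small, $N(N\delta)^\theta\le\eta$. Hence, for $|s|,|u|\le\eta/2$ and $|\tau_j|\le N$, all intermediate points stay in the box and
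$$S_sU_u\,h_1^{\tau_1}h_2^{\tau_2}\cdots(0)=\Big(s,\sum_j\tau_j\Delta_j,u\Big)+\big(O(N\delta),O(1),O(N\delta)\big).$$
On the boundary of the parameter box, the straight homotopy from this map to its linear part avoids $0$. So the map has nonzero degree at $0$. By (F2), the corresponding map for any $g$ close to $f$ covers a fixed neighborhood of $x$. \qed

\section{The resonance is removed by $C^2$ small perturbations}\label{res}

Fix $f\in\PH^2_m(M)$. A $C^2$ small twist of radius $\rho$ changes $\Theta$ by slightly less than $\rho^2$ times the volume of its support. To detect this effect, we need returns to the support to have probability not much larger than $\rho^2$.

\subsection{Close returns}

\begin{lema}\label{returns}
For every $\eps>0$ there is $C$ such that $m\{x:d(f^jx,x)\le t\}\le Ct^{2-\eps}$ for all $j\ge1$ and $t>0$.
\end{lema}

\begin{proof}
Call this set $A(t)$. Fix a large $K$, let $t$ be small in terms of $K$, and work in one of finitely many charts. For $a\in t\Z^{d_s}$ and $a'\in t\Z^{d_u}$ of norm at most $Kt$, the map $f^{-j}U_{a'}f^jS_a$ sends $A(t)$ into $A(CKt)$. It distorts volume by a bounded factor.

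These images overlap boundedly. Indeed, given an image point $x'$, put $x''=f^{-j}U_{-a'}f^jx'$ and $x=S_{-a}x''$. Then
$$f^jx-x=(f^jx'-x')+\mathbf u(a')+\mathbf s(a,a'),$$
where $\mathbf u=(f^jx''-f^jx')-(x''-x')$ and $\mathbf s=(f^jx-f^jx'')-(x-x'')$. These vectors are within $t$ of $E^u(x')$ and $E^s(x')$ respectively. So the condition $x\in A(t)$ determines each of them up to $Ct$. Since $f^{-j}$ and $f^j$ contract the respective leaves, $\mathbf u$ is bi-Lipschitz in $a'$ and $\mathbf s$ is bi-Lipschitz in $a$. This leaves boundedly many pairs $(a,a')$.

As $d_s+d_u\ge2$, we get $m(A(t))\le CK^{-2}m(A(CKt))$, with $C$ independent of $K$ and $j$. Iterating this inequality proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

The function $\Theta$ is continuous. Suppose it vanishes on a $C^2$ neighborhood of $f$.

Take a volume preserving chart whose first two axes are tangent at the origin to $E^u$ and $E^c$. Write $z=(z',z'')\in\R^2\times\R^{d-2}$. Fix a nonzero bump function $\phi(|z'|,z'')\ge0$, even in $z''$ and supported away from $z'=0$. Let $\psi=\psi_{\rho,\delta}$ rotate $z'$ by the angle $\vartheta$ defined by
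$$2|z'|\sin(\vartheta/2)=\delta\,\phi(|z'|/\rho,z''/\rho).$$
This map is conservative and odd. We take $\delta$ comparable to $\rho^{2+\theta/4}$ and put $\epsilon=\delta/\rho$. Then $\psi\to{\rm id}$ in $C^2$ as $\rho\to0$. Write $w=\psi-{\rm id}$. We have $\int w=0$ and
$$Dw(z)=\epsilon\,DZ(z/\rho)+O(\epsilon^2)$$
for a fixed compactly supported field $Z$ with $\partial_1Z_1\not\equiv0$. The vector $w$ has length $\delta\phi$ and uniformly distributed direction. Thus \emph{the law of $w$ under $\rho^{-d}dz$ depends on $\delta$ but not on $\rho$}. Let $\psi_p$ be the same twist centered at $p$.

Let $\omega^u$ be the $d_u$-form with kernel $E^s\oplus E^c$ and unit norm on $E^u$. For $g=f\psi_p$, let $V_g$ be the multivector spanning $E^u_g$ with $\omega^u(V_g)=1$. Signs play no role. Since $f^*\omega^u=\pm\det(Df|_{E^u})\,\omega^u$ and $\psi_p$ preserves $m$,
$$\int\log|\det Dg|_{E^u_g}|\,dm-\int\log|\det Df|_{E^u}|\,dm=\int\log\big|\omega^u_{\psi_px}(D\psi_pV_g(x))\big|\,dm(x).$$
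The integrand is $O(\rho^{2\theta})$ and vanishes outside the support of $\psi_p$. If the first $C\log(1/\rho)$ backward iterates of $x$ miss that support, then $V_g(x)$ is within $\rho^3$ of the multivector $V^u_x$ of $f$. The same applies to $f^{-1}$, with $\omega^s$ and $V^s$, because $(f\psi_p)^{-1}$ is conjugate to $f^{-1}\psi_p^{-1}$. Put
$$F(x,w,L)=\tfrac1{d_u}\log|\omega^u_{x+w}(LV^u_x)|-\tfrac1{d_s}\log|\omega^s_{x+w}(LV^s_x)| .$$

Integrate the identity $\Theta(f\psi_p)+\Theta(f\psi_p^{-1})-2\Theta(f)=0$ against $\rho^{-d}\varpi(p)\,dp$, where $\varpi\ge0$ is a fixed nonzero smooth function supported near the origin. By Lemma \ref{returns}, the returning points contribute $O(\rho^{2+\theta})=o(\epsilon^2)$. In the term with $\psi^{-1}$, substitute $-\psi(z)$ for $z=x-p$. At that point $\psi^{-1}$ has displacement $w(z)$ and derivative $D\psi(z)^{-1}$. We find
\begin{equation}\label{avg}
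\rho^{-d}\iint\Big[\varpi(x-z)F(x,w,D\psi)+\varpi(x+\psi z)F(x,w,D\psi^{-1})\Big]dz\,dx=o(\epsilon^2),
\end{equation}
where $D\psi^{-1}$ means the inverse matrix of $D\psi(z)$. For $B=O(\epsilon)$, expand
$$F(x,w,I+B)=F_0(x,w)+F_1(x)B+F_1'(x,w)B+F_2(x)(B)+o(\epsilon^2).$$
Here $F_2(x)$ is a quadratic form, and $F_0,F_1'=O(\delta^\theta)$. We estimate the four contributions to \eqref{avg}.

\begin{itemize}
\item The two weights add up to $2\varpi(x)+O(\rho^2)$. So $F_0$ contributes a quantity $c(\delta)$ that does not depend on $\rho$, plus $O(\delta^\theta\rho^2)$.
\item For $F_1$, undo the substitution and integrate by parts in $z$. The displacements of $\psi^{\pm1}$ have mean zero, so the contribution is $O(\delta\rho)$.
\item We have $D\psi+D\psi^{-1}-2I=O(\epsilon^2)$, and the weights differ by $O(\rho)$. So $F_1'$ contributes $O(\delta^\theta\epsilon\rho)$.
\item $F_2$ contributes $(Q+o(1))\epsilon^2$, where $Q=2\iint\varpi(x)F_2(x)(DZ(z))\,dz\,dx$.
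\end{itemize}

The range of $DZ$ lies in the plane of the first two axes, so $F_2(0)(DZ)=-(\partial_1Z_1)^2/(2d_u)$. Hence $Q<0$ if the support of $\varpi$ is small. All the error terms are $o(\epsilon^2)$, and therefore
$$c(\delta)+Q\,\delta^2/\rho^2=o(\epsilon^2).$$
Subtracting the identities for $(\rho,\delta)$ and $(\rho/2,\delta)$ gives $Q=0$, a contradiction. \qed

\section{Nondegenerate templates imply ergodicity}\label{erg}

Let $g\in\N$ be conservative and $C^r$, with $r\in\{2,3\}$. Let $x$ be an admissible point; we discard null sets of such points freely. In this section a subscript $j\ge0$ on a point or a vector denotes its image under $g^{-j}$.

\subsection{Coordinates along the past orbit}

Write $T_xM=E^+\oplus E^0\oplus E^s$, where $E^+$ carries the positive exponents. Let $\chi_0$ be the smallest positive exponent, and $d_0=\dim E^0$. At the points $x_j$ take tempered $C^r$ charts with coordinates $(p,c,s)$ and axes tangent to Oseledets spaces. We write $q=(c,s)$, and require that the local Pesin unstable manifold be $\{q=0\}$. To obtain such charts, choose them measurably by (F4) and restrict to a set on which they are uniformly bounded. The gaps between visits to that set are $o(j)$, and between visits we transport the chart by $g$.

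We write $A\lesssim B$ for $A\le e^{o(n)}B$, where $n$ is the length of the orbit segment under consideration. We shall use repeatedly the following standard consequence of the existence of Lyapunov norms.

\begin{enumerate}
\item[(L)] Let $A_j$, $j\le n$, be the restriction of $Dg(x_j)$ to a sum of Oseledets spaces with exponents in $[\mu_-,\mu_+]$. Suppose $\|A_j'-A_j\|\le C(e^{-bj}+e^{-bn})$. Then a product of $i$ consecutive $A'_j$ has norm $\lesssim e^{\mu_+i}$, and its inverse has norm $\lesssim e^{-\mu_-i}$.
\end{enumerate}

The derivative of $g$ at the origin of a chart is block diagonal. Hence $Dg|_{E^s(z)}$, read in the $s$-coordinates, differs from its value at the origin by at most $e^{o(j)}|z|$. The same holds for $E^u$ and for $E^c\oplus E^u$.

Fix unit Oseledets vectors $u,v$ at $x$, with exponents $\chi$ and $-\chi'$. Let $\tilde v_j(z)$ be the vector of $E^s(z)$ whose $s$-coordinate, in the chart at $x_j$, is $v_j$. Let $D$ be a small disk around $x$ in $\{q=0\}$. For $y$ in a neighborhood of $D$ in $\{q=0\}$, and $|t|\le t_0$ with $t_0$ small, define
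$$\phi_t(y)=\lim_n g^n(y_n+tu_n),\qquad v(y)=\lim_nDg^n\,\tilde v_n(y_n)\in E^s(y).$$
At time $-n$, consecutive terms differ by a relative error $\lesssim e^{-\chi_0n}$. Since $\chi$ and $-\chi'$ are the largest exponents in $TM$ and in $E^s$, (L) shows that the convergence is exponential. Both limits are therefore H\"older in $y$, and
\begin{equation}\label{limits}
|\phi_t(y)_j-y_j-tu_j|\le e^{-(\chi+\chi_0)j+o(j)},\qquad |v(y)_j-\tilde v_j(y_j)|\le e^{(\chi'-\chi_0)j+o(j)}.
\end{equation}
If $y=\phi_t(x)$, then $|y_j|\le e^{-\chi j+o(j)}$, and $\chi_0$ may be replaced by $\chi$ in the second inequality.

Let $G_k(y)$ be the map induced by $Dg^k(y_k)$ on the $q$-coordinates. By (L) its norm is at most $e^{o(k)}$. Let $\pi_y$ be the projection from the $q$-coordinates to the $c$-coordinates along $dq(E^s(y))$. Put
$$\T_k(y,t)=\pi_y\,G_k(y)\,dq\big(v(\phi_ty)_k\big)\in\R^{d_0}.$$
This is H\"older in $y$, with a fixed exponent and constant $e^{Ck}$.

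\subsection{Quadrilaterals act as translations}

Let $b_1=\frac12\min(\chi_0,\gamma,\chi-\chi')$, omitting the last entry in the critical case. For large $n$ put
$$\rho=e^{-b_1n},\qquad\eta=\rho^{\theta^2/2},\qquad\delta=\eta\,e^{-\chi'n}.$$
In this subsection $O(B)$ denotes a quantity $\lesssim B$.

Let $y=(p,0,0)\in D$, $|c|\lesssim\delta$ and $|s|\le\rho$. We define $Z(p,c,s)$ as the point $z$ of the local stable leaf of $(p,c,0)$ whose backward orbit follows that of $y$ for $n$ steps, and for which $z_n$ has $s$-coordinate $s$. It is unique, because $s$ is a coordinate on the local stable leaves near $x_n$.

To find it, consider the plane $\{s={\rm const}\}$ through $S_sy_n$. The exponents in $E^c\oplus E^u$ are at least $\gamma-\chi'$. By the graph transform and (L), the image of this plane under $g^n$ contains a disk around $g^nS_sy_n$, almost tangent to $E^c\oplus E^u$, of radius exponentially larger than $\delta$. On that disk $g^{-j}$ has Lipschitz constant $\lesssim e^{(\chi'-\gamma)j}$. The disk meets the stable leaf at $z$, and
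\begin{equation}\label{cell}
|z_j-y_j|\lesssim\delta e^{\chi'j}\big(e^{-\gamma j}+\rho/\eta\big)\quad(0\le j\le n),\qquad |z_n|\lesssim\rho .
\end{equation}
We use $(p,c,s)$ as coordinates for $Z(p,c,s)$.

By (F2), the density of $m$ in these coordinates is, up to a factor $1+O(e^{-bn})$, a smooth positive function of $p$ times the Jacobian of $g^n$ along the stable leaf, read in the $s$-coordinates. That Jacobian is a product of $n$ H\"older factors. So the density changes by a factor $1+O(e^{-bn})$ between any two points whose $p$-coordinates are exponentially close.

For $|\epsilon|\le1$ and $|t|\le t_0$, let $a=\epsilon\delta v_n$ and
$$h_{\epsilon,t}=g^n\circ U_{-tu_n}S_{-a}U_{tu_n}S_a\circ g^{-n},$$
with slides in the chart at $x_n$. This map moves points along stable and unstable leaves. Its Jacobian with respect to $m$ is $1+O(e^{-bn})$, by (F2) and the invariance of $m$.

\begin{lema}\label{loop}
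If $\beta>0$ is small and $\beta n\le k\le2\beta n$, then $h_{\epsilon,t}$ changes $p$ by $O(\eta^\theta)$, changes $s$ by $O(\rho^2)$, and changes $c$ by
$$-\epsilon\delta\,\T_k(y,t)+t\,\pi_yG_k(y)\mathsf L+O(\delta e^{-bk}).$$
The vector $\mathsf L=O(\delta)$ depends only on $n,k,\epsilon$. It is zero in the subcritical case.
\end{lema}

\begin{proof}
Let $z^0=z,z^1,\dots,z^4$ be the successive corners of the quadrilateral, and let $y'=\phi_t(y)$. The constants $b,C$ below do not depend on $\beta$. We choose $\beta$ so small that the finitely many terms of the form $e^{Ck}\eta^b$ that arise are at most $e^{-k}$.

\emph{The four sides.} At time $-n$, an unstable side equals $\pm tu_n+O(\eta^\theta e^{-\chi n})$. Compare its iterates with $\pm(y'_j-y_j)$, and those of the stable sides with the vectors $v(\cdot)_j$. Going through the sides in order, (L) and \eqref{limits} give, for $0\le j\le n$,
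\begin{align*}
z^1_j-z^0_j&=\epsilon\delta\,v(y)_j+O(\eta^b\delta e^{\chi'j}),& z^2_j-z^1_j&=y'_j-y_j+O(\eta^\theta e^{-\chi j}),\\
z^3_j-z^2_j&=-\epsilon\delta\,v(y')_j+O(\eta^b\delta e^{\chi'j}),& z^4_j-z^3_j&=y_j-y'_j+O(\eta^\theta e^{-\chi j}).
\end{align*}
In particular each corner follows $y$ or $y'$ within $O(\eta^\theta)$, which justifies the use of (L) by induction. By (F2), $z^1_n=S_a(0)+O(\rho^\theta)$ and $z^3_n=O(\rho^\theta)$. The assertions on $p$ and $s$ follow.

\emph{The $q$-component of an unstable side.} We need a sharper estimate for this component. Let $(p_j,q_j)$ be the initial corner of such a side at time $-j$, and let $(\Delta p_j,\Delta q_j)$ be the side. Let $Q_j$ be the $q$-component of $g$ in the chart at $x_j$. Since $Q_j(p,0)=0$,
\begin{equation}\label{rec}
\Delta q_{j-1}=A'_j\Delta q_j+\big[Q_j(p_j+\Delta p_j,q_j)-Q_j(p_j,q_j)\big],
\end{equation}
where the bracket is $O(|\Delta p_j||q_j|)$, and $A'_j$ is a perturbation of $\partial_qQ_j(0)$ to which (L) applies with $\mu_+=0$. We have $|\Delta p_j|\lesssim e^{-\chi j}$ and $|q_j|\lesssim\delta e^{\chi'j}$. For the second unstable side, the latter bound uses the estimate that we now prove for the first.

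In the subcritical case, \eqref{rec} gives
$$|\Delta q_j|\lesssim e^{-\chi n}+\delta e^{-(\chi-\chi')j}\lesssim\delta e^{-b_1j}.$$

In the critical case we first show that $|\Delta q_j|\lesssim\delta$. Fix a small $\eps>0$, and start \eqref{rec} at the earlier time $-n'$ for which $e^{-\chi n'}$ is comparable to $\delta e^{\eps n}$. All exponents are at least $-\chi$, and those in $E^u$ equal $\chi$. So by (L) the bounds on $q_j$ and on the length of the side persist up to $j=n'$. This gives $|\Delta q_j|\lesssim\delta e^{\eps n}$, and $\eps$ is arbitrary.

For $j\ge k$ all corners are $O(e^{-bk})$. Since $g$ is $C^3$, \eqref{rec} becomes
$$\Delta q_{j-1}=\partial_qQ_j(0)\Delta q_j+\partial_p\partial_qQ_j(0)(\Delta p_j,q_j)+O(\delta e^{-bk}).$$
By \eqref{limits} and \eqref{cell}, the error keeps this form if we replace $\Delta p_j$ by $\pm tu_j$, and $q_j$ by $\epsilon\delta v_j$ on the first unstable side and by $0$ on the second. The initial value $\Delta q_n$ is given by the slope of $E^u$, applied to $\pm tu_n$. We may evaluate that slope at $S_a(0)$ for the first side, and at $0$, where it vanishes, for the second. The resulting error is $O(\rho^{\theta^2}e^{-\chi n})=O(\delta\eta)$. The recurrence is now linear in $t$ and does not involve $z$. Hence the two unstable sides contribute $t\mathsf L+O(\delta e^{-bk})$ at time $-k$, with $\mathsf L$ as stated.

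\emph{The last $k$ iterates.} In both cases we have proved
$$q(z^4_k)-q(z^0_k)=\epsilon\delta\,dq\big(v(y)_k-v(y')_k\big)+t\mathsf L+O(\delta e^{-bk}).$$
Both points are within $O(\eta^\theta)$ of $y_k$, and have $q$-coordinates $O(e^{Ck}\delta)$. The map $g^k$ preserves $\{q=0\}$ and has $C^2$ norm at most $e^{Ck}$. Thus applying $g^k$ and then projecting to $\{s=0\}$ along stable leaves acts on these $q$-coordinates as $\pi_yG_k(y)$, up to $O(e^{Ck}\eta^b\delta)$. Finally, $\pi_yG_k(y)$ annihilates $dq(v(y)_k)$.
\end{proof}

Apply the lemma to one quadrilateral with both $k$ and $k+1$. We find that $\T_{k+1}-\T_k$ is exponentially close to a linear function of $t$. The slope of that function is at most $e^{o(k)}$, and is zero in the subcritical case. Put $\mathsf l_k=0$ in the subcritical case, and $\mathsf l_k(y)=\T_k(y,t_0)/t_0$ in the critical case. Then there is a continuous function $\T$ with
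\begin{equation}\label{template}
\T_k(y,t)=\T(y,t)+t\,\mathsf l_k(y)+O(e^{-bk}),\qquad|\mathsf l_k|\le e^{o(k)}.
\end{equation}
The curve $t\mapsto\T(x,t)$ is the \emph{template} of $x$. The point $x$ is \emph{nondegenerate} if its template spans $\R^{d_0}$.

\subsection{Proof of Proposition \ref{zeroone}}

Let $X$ be a set of positive measure in the Pinsker algebra. We show that almost every nondegenerate point belongs to $X$. This cannot hold for both $X$ and its complement, so the Pinsker algebra is trivial.

By (F4) and (F2), slides preserve $X$ modulo null sets. We may take $X$ to be a union of stable leaves. Let $x$ be nondegenerate, and let $\varphi(p,c)$ be the indicator function of $X$ on the transversal $\{s=0\}$ at $x$.

We first produce translations in all directions of $\R^{d_0}$. In the subcritical case, choose $d_0$ values of $t$ for which the vectors $\T(x,t)$ form a basis. In the critical case, choose $d_0$ triples with $t_1+t_2+t_3=0$ for which the sums $\sum_i\T(x,t_i)$ form a basis. This is possible: a covector annihilating all such sums would make $\T(x,\cdot)$ linear, and $\T(x,t_0)=0$. After shrinking $D$, these vectors or sums, evaluated at $y=(p,0,0)$, are the columns of an invertible matrix $\Delta(p)$.

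For $\epsilon\in[-1,1]^{d_0}$, let $H_\epsilon$ be the composition of the corresponding quadrilaterals, using $\epsilon_i$ for the $i$-th column. The terms linear in $t$ cancel in each triple. If $\beta$ is small, the drift of $p$ between successive quadrilaterals is harmless, by the H\"older continuity of $\T_k$ and $\pi_yG_k(y)$. So, with $\omega=e^{-bn}$,
\begin{equation}\label{shear}
H_\epsilon(p,c,s)=\big(p+O(\omega),\ c-\delta\Delta(p)\epsilon+O(\delta\omega),\ s+O(\rho\omega)\big).
\end{equation}
This map is injective and preserves $\varphi$ almost everywhere. Its Jacobian with respect to $dp\,dc\,ds$ is $1+O(\omega)$.

Let $\varpi(p)=\exp(-1/(r_0^2-|p|^2))$ on a ball $|p|<r_0$ well inside $D$, and $\varpi=0$ elsewhere. Define
$$I(\sigma)=\sigma^{-d_0}\iint\varphi(p,c)\,\varpi(p)\,e^{-|c|/\sigma}\,dp\,dc .$$
Put $\sigma_n=\delta\sqrt\omega$. The Harnack inequality that we need is
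\begin{equation}\label{harnack}
I(\sigma_{n+1})=\big(1+O(\omega^{1/3})\big)\,I(\sigma_n)+O(e^{-n^2}).
\end{equation}
Write $\simeq$ for equality up to errors of this form. Let $\sigma$ be $\sigma_n$ or $\sigma_{n+1}$, and let
$$W(p,c,s)=\varpi(p)\,e^{-|c|/\sigma}\,e^{-n^3|s|/\rho}.$$
By \eqref{shear} and degree theory, the image under $H_\epsilon$ of a box $|c|\le C\delta$, $|s|\le\rho/2$ contains the set where $W\ge e^{-n^3/3}$. Where $\varpi\ge e^{-n^3}$, the gradient of $\log\varpi$ is $O(n^6)$. So changing variables by $H_\epsilon$ in $\int\varphi W$, and then integrating out $s$, gives
$$I(\sigma)\simeq\sigma^{-d_0}\iint\varphi(p,c)\,\varpi(p)\,e^{-|c-\delta\Delta(p)\epsilon|/\sigma}\,dp\,dc .$$
Average this over $\epsilon$ with the weight $e^{-n^3|\epsilon|}$. That weight varies on a scale much larger than $\sigma/\delta$, so
$$I(\sigma)\simeq C_n\iint\varphi(p,c)\,\varpi(p)\,|\det\Delta(p)|^{-1}e^{-n^3|\Delta(p)^{-1}c|/\delta}\,dp\,dc ,$$
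where $C_n$ does not depend on $\sigma$. The right side is the same for both values of $\sigma$, which proves \eqref{harnack}.

By accessibility, a composition of finitely many slides takes a density point of $X$ to $x$. It is a H\"older local homeomorphism with Jacobian bounded below, and it preserves $X$ modulo null sets. Hence $m(X\cap B(x,\sigma))\ge\sigma^C$ for small $\sigma$, and so $I(\sigma_n)\ge e^{-Cn}$ by (F2). The additive error in \eqref{harnack} can therefore be absorbed in the multiplicative one. It follows that $I(\sigma_n)$ has a \emph{positive} limit.

On the other hand, by (F4), for almost every $x\notin X$ almost every point of $D$ is a density point of $M\setminus X$. By (F2), such a point is also a density point of $\{\varphi=0\}$ in the transversal. Averaging in $p$ over balls of radius $\sigma$ changes $I(\sigma)$ by $o(1)$, and dominated convergence then gives $I(\sigma)\to0$. So almost every nondegenerate point lies in $X$. \qed

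\section{Templates are robustly nondegenerate}\label{robust}

We prove Proposition \ref{nondeg}. Suppose that a typical point $x$ as in its statement is degenerate. We will find an $(R,l)$-relation for $f$, with $R$ independent of $l$, provided that $l$ is large and $g$ is close enough to $f$ in terms of $l$. Since $f$ is rough, this is a contradiction. The point is to replace the constants of \S\ref{erg}, which depend on $g$ and $x$, by uniform ones.

Put $\nu=r-1$. If $r=2$, choose $\mu\in(0,1)$ and $\kappa'>0$, depending only on $\kappa$ and $\Lambda$, such that $\mu\chi\ge\chi'+\kappa'$. If $r=3$, put $\mu=3/2$ and $\kappa'=\gamma/2$, so that $\mu\chi\ge\chi+\kappa'\ge\chi'+\kappa'$. Let $\eps_0=\min(1/8,(\nu-\mu)/4)$.

For $j\in\Z$, let $\ell_j=|Dg^ju|$ and $\Gamma_j(t)=g^j\phi_t(x)$. We read curves and forms in the exponential charts at the points $g^jx$. Let $M_j(z)$ be the push-forward of $d_s$-forms by $Dg(z)$, multiplied by the stable Jacobian of $g$ at $g^jx$. By domination and bounded distortion, products of the $M_j$ are uniformly bounded along any orbit whose distances to that of $x$ have bounded sum. They also preserve the norm of the restriction to $E^s$, up to a bounded factor.

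\subsection{An approximate relation}

Let $\xi\ne0$ annihilate the template of $x$, and let $k$ be large. Complete $v$ to an Oseledets basis of $E^s(x)$, with $v$ first. Let $\omega_1,\dots,\omega_{d_s}$ be the dual covectors vanishing on $E^c\oplus E^u$. Pull back $\xi\,dc$ and the $\omega_i$ to $g^{-k}x$, and extend them as constant forms $\xi^k,\omega_i^k$ in the chart of \S\ref{erg}. Then $|\xi^k|\le e^{o(k)}$, and \eqref{template} says that
$$\xi^k\big(v(\phi_tx)_k\big)=t\,\xi\mathsf l_k(x)+O(e^{-bk}).$$
The restriction of $\xi^k$ to $E^s(\Gamma_{-k}(t))$ has norm at most $e^{-\theta\chi k+o(k)}$. Since $\chi\ge\chi'$, the remark after \eqref{limits} allows us to replace $v(\phi_tx)_k$ by $\tilde v_k(\Gamma_{-k}(t))$. Therefore the form
$$\big(\xi^k-t\,\xi\mathsf l_k(x)\,\omega^k_1\big)\wedge\omega_2^k\wedge\dots\wedge\omega^k_{d_s},$$
divided by the stable Jacobian of $g^k$ at $g^{-k}x$, is $O(e^{-bk})$ on $E^s$ along $\Gamma_{-k}$.

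This normalized form has norm at most $e^{\chi'k+o(k)}$. Read it in the exponential chart, and let $\alpha_{-k}(t)$ be its Taylor polynomial of degree $\nu-1$ in $t$. The error is exponentially small, because $\nu\chi>\chi'$, and because $\mathsf l_k=0$ when $r=2$. Define $\alpha_{j+1}(t)=M_j(\Gamma_j(t))\alpha_j(t)$. We obtain
\begin{equation}\label{defect}
\big|\alpha_0(t)|_{E^s}\big|\le e^{-bk}\qquad(|t|\le t_0).
\end{equation}

The form $\alpha_0(0)=\xi\,dc\wedge\omega_2\wedge\dots\wedge\omega_{d_s}$ does not depend on $k$. Since the exponents in $E^0$ are nonpositive,
\begin{equation}\label{growth}
|\alpha_j(0)|\le e^{\chi'|j|+o(k)}\quad(-k\le j\le0),\qquad|\alpha_j(0)|\ge e^{-\chi'j-o(j)}\quad(j\ge0).
\end{equation}
If $r=3$, differentiating the recurrence gives in addition $|\alpha_j'(0)|\le e^{o(k)}$ for $-k\le j\le0$.

\subsection{A time with uniform estimates}

Let $a_j=|\alpha_j(0)|$ if $r=2$, and $a_j=|\alpha_j(0)|+|\alpha'_j(0)|/\ell_j$ if $r=3$. For $j<-k$ put $a_j=a_{-k}$. Then $a_{j+1}\le C_0a_j$, where $C_0$ depends only on $K$ and $\N$. Choose $L$ so large that $(C_0^i\sigma^{-\mu})^{1/L}\le\sigma^{-\eps_0}$ whenever $\sigma\le\lambda^i$. The number $\eps$ of the proposition is $\kappa'/(2L)$.

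Let $H_j$, $j\in\Z$, be the Birkhoff sums of $h$ along the orbit of $x$, with $H_0=0$. Put $P_j=e^{H_j}/\ell_j$. Then $P_i\le CP_j$ for $i\le j$, and the exponential growth rate of $P_j$ is $h^*-\chi\in[0,\eps]$. Consider
$$\Phi_j=a_j\,\ell_j^{\,\mu}\,P_j^{-L}.$$
By \eqref{growth} and the choice of $\mu$ and $\eps$, we have $\Phi_j\le e^{o(k)}$ for all $j\le0$, and $\Phi_j\ge e^{\kappa'j/3}$ for large $j$. Let $N$ maximize $\Phi_j$ over $j\le b'k$, where $b'>0$ is small in terms of the constant $b$ of \eqref{defect}. Then $N\to\infty$ and $e^{-bk}/a_N\to0$ as $k\to\infty$.

From now on, new constants do not depend on $g$, $x$, $k$ or $l$. Put $\sigma_j=\ell_j/\ell_N\le\lambda^{N-j}$. For $j\le N$, the inequality $\Phi_j\le\Phi_N$ gives
\begin{equation}\label{pliss}
a_j\le Ca_N\sigma_j^{-\mu},\qquad P_N/P_j\le\sigma_j^{-\eps_0}.
\end{equation}
Since $h$ is a Lipschitz majorant, it follows that
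\begin{equation}\label{top}
\|Dg^{j-i}(z)\|\le C\sigma_j\,\sigma_i^{-1-\eps_0}\qquad(i\le j\le N)
\end{equation}
along every orbit segment that is within $3\sigma_{i'}$ of $g^{i'}x$ at each time $i'\in[i,j]$.

Use the parameter $\tau=t\ell_N$. Let $\Gamma_{i,j}$ be the image under $g^{j-i}$ of the straight segment $\tau\mapsto\tau Dg^iu/\ell_N$ at $g^ix$. As long as the speeds at the times $i'$ are at most $2\sigma_{i'}$, the chain rule and \eqref{top} give
\begin{equation}\label{curv}
|\Gamma''_{i,j}|\le C\sigma_j\sum_{i'<j}\sigma_{i'}^{1-\eps_0}\le C\sigma_j^{2-\eps_0}.
\end{equation}
So both the bound on the speeds and \eqref{curv} hold on a fixed interval $|\tau|\le\tau_0$. Letting $i\to-\infty$, we see that $\Gamma_j$ differs from its tangent segment by at most $C\tau^2\sigma_j^{2-\eps_0}$.

Let $R_j$ be the difference between $\alpha_j$ and its Taylor polynomial of degree $\nu-1$. The maps $M_j$ are uniformly $C^\nu$, so
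$$R_{j+1}=M_jR_j+O\big(|\tau|^\nu\sigma_j^{\nu-\eps_0}a_j\big),\qquad R_{-k}=0 .$$
By \eqref{pliss} and the choice of $\eps_0$,
\begin{equation}\label{rem}
|R_j|\le C|\tau|^\nu a_N\sigma_j^{\eps_0},\qquad|\alpha_j|\le Ca_N\sigma_j^{-\mu}.
\end{equation}
The Taylor polynomial of $\alpha_N$ in the variable $\tau$ has norm $a_N$. Hence there is an interval $I\subset[0,\tau_0]$ of fixed length on which $|\alpha_N|\ge a_N/C$.

\subsection{End of the proof}

Let $i=N-l$. Consider the polynomial pair formed by the straight segment $\Gamma_{i,i}$ and the Taylor polynomial of $\alpha_i$, and push it forward by $g$ and the $M_j$. By \eqref{top} and \eqref{curv},
$$|\Gamma_{i,j}-\Gamma_j|\le C\sigma_j\sigma_i^{1-2\eps_0}.$$
By \eqref{rem}, the form obtained at time $N$ differs from $\alpha_N$ by at most
$$C|R_i|+Ca_N\sum_{i\le j\le N}\sigma_j^{1-\mu}\sigma_i^{1-2\eps_0}\le Ca_N\lambda^{\eps_0l}.$$
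Take $k$ large in terms of $l$, $g$ and $x$. By \eqref{defect} and (F1), the restriction of this form to $E^s_g$ is, over $I$, at most $C\lambda^{\theta\eps_0l}$ times its norm. At the initial time, the norm of the form over $I$ lies between $a_N/C$ and $Ca_N\Lambda^{2l}$.

For fixed $l$, the normalized pairs so obtained lie in a compact family. If $g$ is $C^1$ close enough to $f$, the same conclusions therefore hold, with other constants, when we push forward by $f^l$ and restrict to $E^s_f$. So do \eqref{top} and \eqref{curv} over these $l$ iterates.

Since $f$ is smooth, the computation \eqref{curv} extends by induction on the order. It bounds the derivatives of orders $2$ to $k_0$ of the $f$-iterates of the segment by $C\sigma_j$, because every source term in the chain rule is a product of at least two lower derivatives. The image of the segment under $f^l$ is therefore flat, of a fixed size, on a subinterval of $I$. For large $l$ the segment is tangent to the unstable cone, since it is very short and tangent to $E^u_g$ at its center.

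We have found an $(R,l)$-relation for $f$, with $R$ independent of $l$. Choosing a large $l$ for which $f$ has no such relation, we reach the desired contradiction. This proves Proposition \ref{nondeg}, and completes the proof of the Main Theorem. \qed

\begin{thebibliography}{99}

\bibitem{Av} A. Avila, \emph{On the regularization of conservative maps}, Acta Math. 205 (2010), 5--18.

\bibitem{ACW} A. Avila, S. Crovisier, A. Wilkinson, \emph{$C^1$ density of stable ergodicity}, Adv. Math. 379 (2021), 107496.

\bibitem{AV} A. Avila, M. Viana, \emph{Stable accessibility with 2-dimensional center}, Ast\'erisque 416 (2020).

\bibitem{BB} A. Baraviera, C. Bonatti, \emph{Removing zero Lyapunov exponents}, Ergodic Theory Dynam. Systems 23 (2003), 1655--1670.

\bibitem{BP} M. Brin, Ya. Pesin, \emph{Partially hyperbolic dynamical systems}, Izv. Akad. Nauk SSSR Ser. Mat. 38 (1974), 170--212.

\bibitem{BDP} K. Burns, D. Dolgopyat, Ya. Pesin, \emph{Partial hyperbolicity, Lyapunov exponents and stable ergodicity}, J. Stat. Phys. 108 (2002), 927--942.

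\bibitem{BHHTU} K. Burns, F. Rodriguez Hertz, M. Rodriguez Hertz, A. Talitskaya, R. Ures, \emph{Density of accessibility for partially hyperbolic diffeomorphisms with one-dimensional center}, Discrete Contin. Dyn. Syst. 22 (2008), 75--88.

\bibitem{BW} K. Burns, A. Wilkinson, \emph{On the ergodicity of partially hyperbolic systems}, Ann. of Math. 171 (2010), 451--489.

\bibitem{CW} A. Carbery, J. Wright, \emph{Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$}, Math. Res. Lett. 8 (2001), 233--248.

\bibitem{Co} B. Cooper, \emph{Stable ergodicity of expanding on average partially hyperbolic diffeomorphisms with two-dimensional center}, arXiv:2610.24946.

\bibitem{DW} D. Dolgopyat, A. Wilkinson, \emph{Stable accessibility is $C^1$ dense}, Ast\'erisque 287 (2003), 33--60.

\bibitem{EPZ} A. Eskin, R. Potrie, Z. Zhang, \emph{Geometric properties of partially hyperbolic measures and applications to measure rigidity}, arXiv:2302.12981.

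\bibitem{GPS} M. Grayson, C. Pugh, M. Shub, \emph{Stably ergodic diffeomorphisms}, Ann. of Math. 140 (1994), 295--329.

\bibitem{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{HS} V. Horita, M. Sambarino, \emph{Stable ergodicity and accessibility for certain partially hyperbolic diffeomorphisms with bidimensional center leaves}, Comment. Math. Helv. 92 (2017), 467--512.

\bibitem{LY} F. Ledrappier, L.-S. Young, \emph{The metric entropy of diffeomorphisms I}, Ann. of Math. 122 (1985), 509--539.

\bibitem{LP} M. Leguil, L. P. Pi\~neyr\'ua, \emph{Accessibility for dynamically coherent partially hyperbolic diffeomorphisms with 2D center}, arXiv:2112.12762.

\bibitem{LZ} M. Leguil, Z. Zhang, \emph{$C^r$-prevalence of stable ergodicity for a class of partially hyperbolic systems}, J. Eur. Math. Soc. 24 (2022), 3379--3438.

\bibitem{Pe} Ya. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977), no. 4, 55--114.

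\bibitem{PS89} C. Pugh, M. Shub, \emph{Ergodic attractors}, Trans. Amer. Math. Soc. 312 (1989), 1--54.

\bibitem{PS00} C. Pugh, M. Shub, \emph{Stable ergodicity and julienne quasi-conformality}, J. Eur. Math. Soc. 2 (2000), 1--52.

\bibitem{PSW} C. Pugh, M. Shub, A. Wilkinson, \emph{H\"older foliations}, Duke Math. J. 86 (1997), 517--546.

\bibitem{HHU} F. Rodriguez Hertz, M. Rodriguez Hertz, R. Ures, \emph{Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle}, Invent. Math. 172 (2008), 353--381.

\bibitem{Ru} D. Ruelle, \emph{Perturbation theory for Lyapunov exponents of a toral map: extension of a result of Shub and Wilkinson}, Israel J. Math. 134 (2003), 345--361.

\bibitem{SW} M. Shub, A. Wilkinson, \emph{Pathological foliations and removable zero exponents}, Invent. Math. 139 (2000), 495--508.

\bibitem{Ts} M. Tsujii, \emph{Exponential mixing for generic volume-preserving Anosov flows in dimension three}, J. Math. Soc. Japan 70 (2018), 757--821.

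\bibitem{TZ} M. Tsujii, Z. Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. 197 (2023), 65--158.

\bibitem{Y} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987), 285--300.

\bibitem{Z} E. Zehnder, \emph{Note on smoothing symplectic and volume-preserving diffeomorphisms}, Lecture Notes in Math. 597, Springer, 1977, 828--854.

\end{thebibliography}

\end{document}
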